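\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}\def\bF{\mathbb{F}}\def\bK{\mathbb{K}}
\def\cA{\mathcal{A}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}\def\cW{\mathcal{W}}
\def\eps{\varepsilon}

\title{Complexity of singularities for Lorentz gases with round scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B\'alint and T\'oth conjectured that typical finite horizon dispersing billiards have singularities of bounded complexity. In dimension three and higher, the literature contains no table for which even a subexponential bound has been verified. We treat the periodic Lorentz gas whose scatterers are balls. In every dimension and for arbitrary centers, if the balls share a radius that is transcendental over the field generated by the centers, then tangencies have frequency zero, uniformly over all orbits, and the complexity is subexponential. The same holds for typical configurations of unequal balls, and all these tables have a measure of maximal entropy.

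In the plane we prove that the complexity is bounded, which is the algebraic form of the conjecture for discs. This makes the super-polynomial mixing theorem of Demers and Korepanov unconditional for typical configurations of discs.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Sinai~\cite{Si70}, the study of dispersing billiards has rested on a comparison between two rates. Unstable manifolds are expanded at collisions and cut at tangencies, and one needs the expansion to win. The cutting is measured by the \emph{complexity} $K_n$, the number of branches of the $n$th iterate of the billiard map that meet at one point. For planar tables with finite horizon, $K_n$ grows at most linearly~\cite{CM06}. This bound underlies the exponential mixing of the smooth invariant measure~\cite{Y98}.

There are two places where the theory asks for more. The first is the measure of maximal entropy (MME) in the plane. Baladi and Demers~\cite{BD20} constructed it under a condition of sparse recurrence to singularities. Climenhaga and Day~\cite{CD26} have removed that condition for existence and uniqueness. Under a stronger form of it, Demers and Korepanov~\cite{DK} proved polynomial decay of correlations. They also showed that the decay is super-polynomial when $K_n$ is bounded.

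The second is dimension $d\ge3$. There $K_n$ can grow exponentially~\cite{BT12}, and the exponential mixing theorem of B\'alint and T\'oth~\cite{BT08} assumes that it grows more slowly than the expansion. Canestrari, Chen and Liverani~\cite{CCL26} have just found a way around this assumption for balls in dimension three. The complexity itself has stayed out of reach. Finding one table that satisfies the assumption, and proving that it is generic, are problems posed in~\cite{Sz17} and recorded as open in~\cite{CCL26,NT26}.

Both needs are addressed by \cite[Conjecture~3.3]{BT08}, which predicts that $K_n$ is bounded for typical tables. In its algebraic form it concerns finite-dimensional families, and the basic such family is the Lorentz gas with round scatterers. Here one cannot perturb the table near a single tangency. Moving one ball moves all its translates, and with them arbitrarily many other collisions of the same orbit.

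In the present work we prove the conjecture for discs in the plane, and we prove that $K_n$ is subexponential for typical configurations of balls in every dimension. The condition of typicality is explicit. For equal balls it excludes countably many radii and places no restriction on the centers. The scatterers may be arbitrarily close to each other. We do not prove that $K_n$ is bounded when $d\ge3$, nor that the MME is unique in that case.

The proof shrinks the balls to points. At transcendental radii, a recurrent tangency must persist when the orbit is continued analytically in the radii. If the orbit can be followed down to radius zero, persistence forces three centers onto a line, and a contradiction follows. The difficulty is that the continued orbit ceases to be a billiard orbit: it passes through scatterers and reflects from their concave side. In the plane such reflections are harmless, by the defocusing mechanism of Bunimovich~\cite{Bu79}. For $d\ge3$ they can destroy hyperbolicity~\cite{Wo90}. Our main estimate shows that this never happens if all squared radii decrease at the same speed. It comes from a supersolution built out of Kelvin transforms of the original orbit.

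Some of the ingredients have a history. Radius zero is the anti-integrable limit studied by Chen~\cite{Ch04}, and nonphysical orbits appear in Hansen's work on pruning~\cite{Ha93}. Sim\'anyi and Sz\'asz~\cite{SS99} obtained generic properties of hard balls by treating the parameters algebraically and letting them degenerate.

Section~\ref{sec:setting} contains the setting and the results. In Section~\ref{sec:shrink} we continue orbits as the balls shrink; the key estimate is Proposition~\ref{prop:super}. Section~\ref{sec:persist} shows that tangencies persist, and Section~\ref{sec:final} completes the proofs.

\section{Setting and Statement of Results}\label{sec:setting}

Let $d\ge2$ and let $\cL\subset\bR^d$ be a lattice. A \emph{table} is an $\cL$-periodic family of pairwise disjoint closed balls, finitely many modulo $\cL$. We always assume \emph{finite horizon}: every line meets the interior of some ball. By compactness there is $\tau_{\max}$ such that every segment longer than $\tau_{\max}$ does so. Let $\tau_{\min}>0$ be the least distance between two balls.

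Let $M$ be the set of pairs $(q,v)$, taken modulo $\cL$, where $q$ lies on one of the spheres and the unit vector $v$ makes an angle $\varphi\le\pi/2$ with the outward normal. Let $T\colon M\to M$ be the billiard map. Tangencies count as collisions, and they form the set $\cS_0=\{\varphi=\pi/2\}$.

\subsection{Singularities, complexity and sparse recurrence}

Set
\[
G_n=\max_{x\in M}\#\{0\le k<n: T^kx\in\cS_0\}.
\]
A point is \emph{regular} if its full orbit avoids $\cS_0$. Its \emph{$n$-itinerary} is the list of balls met at times $0,\dots,n$, up to translation by $\cL$. Let $\cW_n$ be the set of $n$-itineraries of regular points. The \emph{topological entropy} is $h=\lim\frac1n\log\#\cW_n$.

The \emph{complexity} $K_n$ is the maximum over $x\in M$ of the number of elements of $\cW_n$ that occur arbitrarily close to $x$. The billiard flow is continuous. Hence, up to time $n\tau_{\max}$, an orbit close to that of $x$ repeats the nontangential collisions of $x$, hits or misses each ball that $x$ grazes, and meets no other ball. So for any integer $C\ge1+\tau_{\max}/\tau_{\min}$,
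\begin{equation}\label{eq:KG}
K_n\le2^{G_{Cn}}.
\end{equation}

As in~\cite{BD20,DK}, let $s_0(\varphi_0,n_0)$ be the largest proportion of collisions with $\varphi>\varphi_0$ in an orbit segment of length $n_0$. Sparse recurrence means that $h>s_0\log2$ for some $\varphi_0<\pi/2$ and some $n_0$.

We use one standard consequence of finite horizon. There are $m_0\ge1$ and $\Gamma_*>0$ such that
\begin{equation}\label{eq:turn}
\text{among any $m_0$ consecutive collisions, one has $\cos\varphi\ge\Gamma_*$.}
\end{equation}
Otherwise a limit of orbits would contain a long straight segment avoiding the open balls.

\subsection{Statement of main results}

Let $\bF\subset\bR$ be the countable field generated by the coordinates of all the centers. Let $\rho_1<\dots<\rho_p$ be the distinct radii. Our conditions are:
\begin{itemize}
\item[(A)] $\rho_1,\dots,\rho_p$ are algebraically independent over $\bF$.
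\item[(B)] Any three balls with collinear centers have the same radius.
\end{itemize}
For equal balls, (B) is automatic and (A) says that the radius is transcendental over $\bF$.

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume \textup{(A)} and \textup{(B)}. Then $\mu(\cS_0)=0$ for every $T$-invariant Borel probability measure $\mu$, and
\[
G_n=o(n),\qquad K_n=e^{o(n)},\qquad \inf_{\varphi_0<\pi/2,\ n_0\ge1}s_0(\varphi_0,n_0)=0.
\]
\end{thm}

\begin{thm}\label{thm:plane}
Let $d=2$ and assume \textup{(A)}. If a trajectory has more than two tangencies, then they all lie on one straight segment of it. Hence $G_n$ and $K_n$ are bounded, and all the conclusions of Theorem~\ref{thm:main} hold.
\end{thm}

\begin{cor}\label{cor:mixing}
Let $d=2$ and assume \textup{(A)}. Then sparse recurrence holds. With respect to the MME, H\"older observables have correlations that decay faster than any power of $n$. Those of mean zero satisfy the almost sure invariance principle with rate $o(n^\eps)$ for every $\eps>0$.
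\end{cor}

\begin{cor}\label{cor:mme}
Under the hypotheses of either theorem, $h=\max_\mu h_\mu(T)$, where $\mu$ ranges over the $T$-invariant Borel probability measures. The billiard flow also has a measure of maximal entropy.
\end{cor}

\begin{rmk}
We distinguish the pieces of a neighborhood by their itineraries, so that $k$ tangencies produce at most $2^k$ pieces, as in \cite[Section~1.2]{NT26}. With this count, Theorem~\ref{thm:main} verifies the complexity assumption of~\cite{BT08} in every dimension. We do not estimate the number of connected components of a set of points that share an itinerary.
\end{rmk}

\subsection{Discussion of the conditions in Theorems~\ref{thm:main} and~\ref{thm:plane}}

Fix $\cL$ and the number of balls per cell, and regard their centers and radii as parameters. If these are algebraically independent over the field generated by $\cL$, then (A) holds. So does (B). Indeed, among three balls that are not all translates of each other, one can be moved while the other two stay fixed, so collinearity is a nontrivial algebraic relation. Thus both theorems apply outside countably many algebraic hypersurfaces. Tables with finite horizon exist in every dimension~\cite{HZ00} and form an open set of parameters.

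Explicit examples are immediate. N\'andori and T\'oth \cite[Theorem~4.3 and Section~4.2]{NT26} give a table on $\bR^3/\bZ^3$ with eight balls of radius $33/125$, rational centers and $\tau_{\min}>2\cdot10^{-3}$. Enlarging the radius to $33/125+10^{-4}\pi$ gives a table to which Theorem~\ref{thm:main} applies. In the plane, Theorem~\ref{thm:plane} covers the triangular Lorentz gas with unit spacing, for every transcendental radius in the finite horizon range.

Some condition on the radii is necessary. As noted in~\cite{DK}, discs of radii $0.4$ and $\frac12-\frac{0.4}{\sqrt2}$, centered on $\bZ^2$ and $\bZ^2+(\frac12,\frac12)$ respectively, admit a grazing periodic orbit.

\section{Shrinking the scatterers}\label{sec:shrink}

This section uses neither (A) nor (B). Let $I$ be either $\bZ$ or a finite interval $\{i_-,\dots,i_+\}$, and let $I^\circ$ be $I$ without its endpoints.

\begin{defn}
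A \emph{path} is a sequence $y_i=c_i+R_iN_i$, $i\in I$, of consecutive nontangential collision points of a billiard trajectory. Here $c_i$ and $R_i$ are the center and radius of the ball that is hit, and $N_i$ is the unit normal. We write $w_i$ for the unit vector along the flight $[y_i,y_{i+1}]$, and $\Gamma_i>0$ for the cosine of the collision angle. Flights may be tangent to other balls.
\end{defn}

Fix a path. For $t\ge0$ put $r_i=\sqrt{(R_i^2-t)_+}$, and let $B_i$ be the closed ball with center $c_i$ and radius $r_i$. Any two of these balls are equal or disjoint, and consecutive ones are disjoint.

\begin{defn}
Suppose that $r_i>0$ on $I^\circ$, and that $r_{i_\pm}=0$ if $I$ is finite. A \emph{$t$-chain} is a sequence $q_i=c_i+r_i\nu_i$, with $|\nu_i|=1$, that obeys the reflection law
\begin{equation}\label{eq:law}
v_i=U_iv_{i-1},\qquad i\in I^\circ.
\end{equation}
Here $\tau_i=|q_{i+1}-q_i|$, $v_i=(q_{i+1}-q_i)/\tau_i$ and $U_iv=v-2(v\cdot\nu_i)\nu_i$.
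\end{defn}

A chain need not avoid the balls. Its flights satisfy $\tau_{\min}\le\tau_i\le\tau_{\max}+4\rho_p$. For $i\in I^\circ$ put $\gamma_i=v_i\cdot\nu_i$, so that $v_i-v_{i-1}=2\gamma_i\nu_i$. If $\gamma_i<0$, the reflection is from the inside, and both adjacent flights contain a chord of $B_i$ of length $\ell_i=2r_i|\gamma_i|$. Put $\ell_i=0$ at all other indices. Since consecutive balls are disjoint,
\begin{equation}\label{eq:chords}
\tau_i>\ell_i+\ell_{i+1}.
\end{equation}

With a chain we associate the scalar operator
\[
(H\psi)_i=\frac{\psi_i-\psi_{i-1}}{\tau_{i-1}}+\frac{\psi_i-\psi_{i+1}}{\tau_i}+\frac{2\gamma_i}{r_i}\psi_i,\qquad i\in I^\circ.
\]
It describes displacements of the chain into an additional dimension. Inequalities such as $H\ge a$ refer to the self-adjoint operator on $\ell^2(I^\circ)$ obtained by setting $\psi_{i_\pm}=0$.

We also need the linearization $L$ of the equations $U_iv_{i-1}-v_i=0$. It acts on displacements $\xi_i\in\nu_i^\perp$ of the points $q_i$, $i\in I^\circ$, and $(L\xi)_i\in v_i^\perp$. Both sides of \eqref{eq:law} are unit vectors. So near a given chain, \eqref{eq:law} is equivalent to its projection onto the spaces $v_i^\perp$ of that chain.

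The results of this section are the following three propositions. When $I=\bZ$ we write $t_1=\min_iR_i^2$.

\begin{prop}\label{prop:super}
For every $t$-chain with $t>0$ there are numbers $\phi_i\in[-4\rho_p^2,t]$, $i\in I$, such that $(H\phi)_i\ge0$ on $I^\circ$. Moreover:
\begin{itemize}
\item[(a)] If $I=\bZ$ and $t$ lies in a compact set $J\subset(0,t_1)$, then $\sum_{|i-j|\le m}(H\phi)_i\ge b$ for all $j$. The constants $m$ and $b>0$ depend only on $J$, $t_1$ and the table.
\item[(b)] If $I$ is finite and $I^\circ\ne\emptyset$, then $\phi_{i_\pm}\ge0$ and $(H\phi)_{i_-+1}>0$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop:inv}
If $H\ge a>0$, then $L$ is invertible on $\ell^2$ and on $\ell^\infty$, and $\|(L^{-1})_{ij}\|\le C\theta^{|i-j|}$. The constants $C$ and $\theta<1$ depend only on $a$, the table and a lower bound for $r_i$ on $I^\circ$.
\end{prop}

\begin{prop}\label{prop:cont}
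\textup{(a)} Every bi-infinite path extends to a family of $t$-chains, $0\le t<t_1$, which is analytic in $\ell^\infty$ and along which $H$ is positive definite.

\textup{(b)} A finite $t_0$-chain with $H\ge0$ has $H>0$. It extends to an analytic family of $t$-chains with $H>0$ for $t_0\le t<\min_{i\in I^\circ}R_i^2$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:super}}

We work with polynomials on $\bR^d$ of the form $P(x)=a|x|^2+(\text{affine})$, and call $a$ the leading coefficient. For $i\in I^\circ$ define
\[
Q_i(x)=\frac{|x-c_i|^2-r_i^2}{r_i},\qquad
\lambda_i(P)=ar_i-\frac{P(c_i)}{r_i},\qquad
\kappa_iP=P-\lambda_i(P)Q_i.
\]
Let $\iota_i$ be the inversion in $\partial B_i$. Expanding $P$ around $c_i$ gives
\begin{equation}\label{eq:kelvin}
\kappa_iP(x)=\frac{|x-c_i|^2}{r_i^2}\,P(\iota_ix),\qquad
\nu_i\cdot\nabla P(q_i)=\frac{P(q_i)}{r_i}+\lambda_i(P).
\end{equation}
So $\kappa_i$ is a Kelvin transform. It is an involution, and it does not change values on $\partial B_i$. The choice $r_i^2=R_i^2-t$ enters through the identity
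\begin{equation}\label{eq:source}
\lambda_i\bigl(t-|\cdot-y|^2\bigr)=\frac{|y-c_i|^2-R_i^2}{r_i}.
\end{equation}

\begin{lemma}\label{lem:pingpong}
Let $y$ lie outside the open balls of the original table. Starting from $t-|\cdot-y|^2$, apply a sequence of transforms $\kappa_i$ in which consecutive balls are different. Then each $\kappa_i$ is applied to a polynomial $P$ with $\lambda_i(P)\ge0$. In particular, the leading coefficient is always at most $-1$.
\end{lemma}

\begin{proof}
This is the usual ping-pong argument for reflection groups. We have $\lambda_i(Q_i)=2$, while for $B_j\ne B_i$ disjointness gives
\[
\lambda_j(Q_i)=-\frac{|c_i-c_j|^2-r_i^2-r_j^2}{r_ir_j}\le-2.
\]
Suppose that $\lambda_i(P)\ge0$, and that $\lambda_i(P)+\lambda_j(P)\ge0$ whenever $B_j\ne B_i$. At the start this holds by \eqref{eq:source}. Then for $B_j\ne B_i$,
\[
\lambda_j(\kappa_iP)\ge\lambda_j(P)+2\lambda_i(P)\ge\lambda_i(P)=-\lambda_i(\kappa_iP)\ge0.
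\]
So the same supposition holds for $\kappa_iP$, with any other ball in place of $B_i$.
\end{proof}

Parametrize the path by arclength as $y(\sigma)$, with $y(\sigma_i)=y_i$. Parametrize the chain by arclength as $x(s)$, with $x(s_i)=q_i$. For each flight index $j$ and each $\sigma$, define $P^j_\sigma$ by
\[
P^j_\sigma=t-|\cdot-y(\sigma)|^2\quad\text{if }\sigma_j\le\sigma\le\sigma_{j+1},
\qquad
P^{j-1}_\sigma=\kappa_jP^j_\sigma\quad\text{for }j\in I^\circ.
\]
These rules agree at $\sigma=\sigma_j$, since \eqref{eq:source} vanishes for $i=j$ and $y=y_j$.

Let $A_j=[s_j-\ell_j,s_j+\ell_j]$. These intervals are disjoint by \eqref{eq:chords}. On $A_j$ we have $x(s)\in B_j$. Between $A_j$ and $A_{j+1}$, the point $x(s)$ is outside the interiors of $B_j$ and $B_{j+1}$. Define the continuous function
\[
\Phi(s,\sigma)=
\begin{cases}
P^j_\sigma(x(s))&\text{if }s_j+\ell_j\le s\le s_{j+1}-\ell_{j+1},\\
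P^j_\sigma(x(s))&\text{if }s\in A_j,\ j\in I^\circ,\ \sigma\ge\sigma_j,\\
P^{j-1}_\sigma(x(s))&\text{if }s\in A_j,\ j\in I^\circ,\ \sigma\le\sigma_j.
\end{cases}
\]
Below, a jump means the right limit minus the left limit.

\begin{lemma}\label{lem:s}
For fixed $\sigma$, we have $\Phi_{ss}\le-2$ away from the points $s_j$ and $s_j\pm\ell_j$. The jump of $\Phi_s$ at $s_j$, $j\in I^\circ$, is at most $(2\gamma_j/r_j)\Phi(s_j,\sigma)$. All its other jumps are nonpositive.
\end{lemma}

\begin{proof}
The first claim is the bound on leading coefficients in Lemma~\ref{lem:pingpong}. For the jumps on $A_j$ we may assume that $\sigma\ge\sigma_j$, by time reversal. Put $P=P^j_\sigma$ and $\lambda=\lambda_j(P)$. Lemma~\ref{lem:pingpong} gives $\lambda\ge0$. Just before $A_j$ we have $\Phi=(P-\lambda Q_j)(x(s))$. On $A_j$ and just after it, $\Phi=P(x(s))$.

Dropping the term $-\lambda Q_j$ at $s_j-\ell_j$ contributes the jump $-2\lambda|\gamma_j|$. By \eqref{eq:kelvin}, the change of direction at $s_j$ contributes
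\[
2\gamma_j\,\nu_j\cdot\nabla P(q_j)=\frac{2\gamma_j}{r_j}P(q_j)+2\gamma_j\lambda.
\]
If $\gamma_j\ge0$, the two contributions occur at the same point and the terms in $\lambda$ cancel. If $\gamma_j<0$, both terms in $\lambda$ are nonpositive.
\end{proof}

\begin{lemma}\label{lem:sigma}
For $\sigma_k<\sigma<\sigma_{k+1}$ we have $\Phi_{\sigma\sigma}\le-2$, and $|\Phi_{s\sigma}|\le2$ wherever $\Phi_\sigma=0$. The jump of $\Phi_\sigma$ at $\sigma_k$, $k\in I^\circ$, is at most $-2\Gamma_kt/R_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:kelvin}, for $\sigma_k\le\sigma\le\sigma_{k+1}$,
\[
\Phi(s,\sigma)=W\,\bigl(t-|g(x(s))-y(\sigma)|^2\bigr),\qquad W=\|Dg(x(s))\|^{-1},
\]
where $g$ is a possibly empty composition of inversions in consecutive spheres. By the definition of $\Phi$, the first inversion is applied at a point outside the interior of its ball. The image lies in that ball, hence outside the next one, and so on. So every factor of $W$ is at least $1$. Therefore
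\[
\Phi_\sigma=2W\,\bigl(g(x(s))-y(\sigma)\bigr)\cdot w_k,\qquad\Phi_{\sigma\sigma}=-2W\le-2.
\]
Where $\Phi_\sigma=0$, the derivative of $W$ does not contribute to $\Phi_{s\sigma}$. There $|\Phi_{s\sigma}|=2W|(Dg\,x'(s))\cdot w_k|\le2$.

For the jump, we omit the index $k$ from $c,R,r,N,\Gamma$. The one-sided derivatives of $t-|x-y(\sigma)|^2$ at $\sigma_k$ are
\[
P_+(x)=2(x-y_k)\cdot w_k,\qquad P_-(x)=2(x-y_k)\cdot w_{k-1}.
\]
They satisfy $P_+-P_-=4\Gamma(x-y_k)\cdot N$ and $\lambda_k(P_\pm)=\pm2R\Gamma/r$.

If $s\in A_k$, the jump is the value of $P_+-P_-$ at $x(s)\in B_k$. This is at most $-4\Gamma(R-r)\le-2\Gamma t/R$. If $s\notin A_k$, then up to a factor which is at least $1$, the jump is a value of the polynomial
\[
\kappa_kP_+-P_-=P_+-\kappa_kP_-
=-2\Gamma\Bigl(\frac R{r^2}\Bigl|x-c-\frac{r^2}RN\Bigr|^2+\frac tR\Bigr).
\]
This is again at most $-2\Gamma t/R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
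By Lemma~\ref{lem:sigma}, $\Phi$ is uniformly concave in $\sigma$. So it has a unique maximizer $\sigma^*(s)$, which is continuous in $s$. Put
\[
\phi(s)=\Phi(s,\sigma^*(s)),\qquad\phi_i=\phi(s_i),\qquad
E=\{s:\sigma^*(s)=\sigma_k\text{ for some }k\in I\}.
\]

Cut the $s$-axis at the points $s_j$ and $s_j\pm\ell_j$. On each closed piece, $\Phi_s$ is jointly continuous. Hence $\phi$ is $C^1$ there, with $\phi'(s)=\Phi_s(s,\sigma^*(s))$. The jumps of $\phi'$ therefore obey the bounds of Lemma~\ref{lem:s}.

On each piece $\sigma^*$ is semialgebraic. Up to finitely many points, the piece is thus a finite union of open intervals of two kinds. On the first kind, $\sigma^*$ equals some $\sigma_k$, and $\phi''\le-2$. On the second kind, $\sigma^*$ stays in some $(\sigma_k,\sigma_{k+1})$ and solves $\Phi_\sigma=0$. There the two lemmas give
\[
\phi''=\Phi_{ss}-\frac{\Phi_{s\sigma}^2}{\Phi_{\sigma\sigma}}\le-2+\frac42=0.
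\]
So in the sense of distributions,
\[
\phi''\le-2\cdot\mathbf 1_E+\sum_{j\in I^\circ}\frac{2\gamma_j}{r_j}\phi_j\,\delta_{s_j}.
\]
Let $\chi_i$ be the piecewise linear function with $\chi_i(s_j)=\delta_{ij}$. Integrating against it gives
\begin{equation}\label{eq:gain}
(H\phi)_i\ge2\int_E\chi_i\,ds\ge0,\qquad i\in I^\circ.
\end{equation}

Put $u_i=|q_i-y_i|\le2\rho_p$. Then $\Phi(s_i,\sigma_i)=t-u_i^2$, and the one-sided $\sigma$-derivatives at this point have modulus at most $2u_i$. Since $\Phi_{\sigma\sigma}\le-2$,
\begin{equation}\label{eq:lag}
t-u_i^2\le\phi_i\le t,\qquad|\sigma^*(s_i)-\sigma_i|\le2\rho_p.
\end{equation}

For (a), use \eqref{eq:turn} to find $k$ with $|k-j|\le m_0$ and $\Gamma_k\ge\Gamma_*$. Choose an integer $m_1>2\rho_p/\tau_{\min}$ and put $\delta=2\Gamma_*t/\rho_p$. Let $Y(s)$ be the right $\sigma$-derivative of $\Phi$ at $(s,\sigma_k)$. The left derivative is at least $Y(s)+\delta$. Hence $s\in E$ whenever $-\delta\le Y(s)\le0$.

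By \eqref{eq:lag}, $\sigma^*(s_{k-m_1})<\sigma_k<\sigma^*(s_{k+m_1})$. So $Y(s_{k-m_1})<-\delta$ and $Y(s_{k+m_1})>0$. Between these two points $Y$ is continuous, and piecewise it is the value at $x(s)$ of a polynomial obtained from $P_+$ by at most $m_1+1$ transforms. It is therefore Lipschitz, uniformly for $t\in J$. Thus $E\cap[s_{k-m_1},s_{k+m_1}]$ has length bounded below. Summing \eqref{eq:gain} proves (a), with $m=m_0+m_1$.

For (b), we have $q_{i_\pm}=c_{i_\pm}$, so $\phi_{i_\pm}\ge t-R_{i_\pm}^2\ge0$. Also $\Phi_\sigma(s_{i_-},\sigma_{i_-})=-2R_{i_-}\Gamma_{i_-}<0$. Hence $\sigma^*(s)=\sigma_{i_-}$ for all $s$ near $s_{i_-}$, and \eqref{eq:gain} gives $(H\phi)_{i_-+1}>0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inv}}

Write $v_i=\gamma_i\nu_i+\sqrt{1-\gamma_i^2}\,e_i$ with a unit vector $e_i\perp\nu_i$. Then $e_i'=\gamma_ie_i-\sqrt{1-\gamma_i^2}\,\nu_i$ is a unit vector orthogonal to $v_i$. Decompose $\xi_i=\eta_i+\zeta_ie_i$, where $\eta_i\perp\nu_i,e_i$ and $\zeta_i\in\bR$. The projection of $\xi_i$ onto $v_i^\perp$ is
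\[
z_i=\eta_i+\gamma_i\zeta_ie_i',
\]
and its projection onto $v_{i-1}^\perp$ is $U_iz_i$. Put $z_{i_\pm}=0$. The variation of $v_i$ is $(U_{i+1}z_{i+1}-z_i)/\tau_i$, and that of $\nu_i$ is $\xi_i/r_i$. Differentiating \eqref{eq:law} gives
\begin{equation}\label{eq:L}
(L\xi)_i=(Dz)_i+\frac2{r_i}(\gamma_i\eta_i+\zeta_ie_i'),
\end{equation}
where $D$ is the bounded self-adjoint operator with
\[
\langle Dz,z\rangle=\sum_i\frac{|U_{i+1}z_{i+1}-z_i|^2}{\tau_i}.
\]

Let $z_i^-=\gamma_i\zeta_ie_i'$ if $\gamma_i<0$, and $z_i^-=0$ otherwise. Put $z^+=z-z^-$, which is orthogonal to $z^-$. Then
\begin{align*}
\langle L\xi,z^+-z^-\rangle
&=\langle Dz^+,z^+\rangle-\langle Dz^-,z^-\rangle+\sum_i\frac2{r_i}\bigl(\gamma_i|\eta_i|^2+|\gamma_i|\zeta_i^2\bigr)\\
&\ge\Bigl[\langle Dz^+,z^+\rangle+\sum_i\frac{2\gamma_i}{r_i}|z_i^+|^2\Bigr]
+\Bigl[\sum_{\gamma_i<0}\frac{4|z_i^-|^2}{\ell_i}-\langle Dz^-,z^-\rangle\Bigr].
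\end{align*}
By the triangle inequality, the first bracket is at least $\langle H\psi,\psi\rangle\ge a\|z^+\|^2$, where $\psi_i=|z_i^+|$. For the second, \eqref{eq:chords} and Cauchy--Schwarz give
\[
\frac{(|z_i^-|+|z_{i+1}^-|)^2}{\tau_i}\le\frac{|z_i^-|^2}{\ell_i}+\frac{|z_{i+1}^-|^2}{\ell_{i+1}},
\]
where terms with $\ell=0$ are omitted. So the second bracket is at least $\sum2|z_i^-|^2/\ell_i\ge\|z^-\|^2/\rho_p$.

It follows that $\|z\|\le C\|L\xi\|$. This bounds $\eta$, and \eqref{eq:L} then bounds $\zeta$. Hence $\|\xi\|\le C\|L\xi\|$ in $\ell^2$.

To see that $L$ is onto, identify $e_i$ with $e_i'$. Then $L=DX+Z$, where $X_i=\operatorname{diag}(1,\gamma_i)$ and $Z_i=\frac2{r_i}\operatorname{diag}(\gamma_i,1)$ in the coordinates $(\eta_i,\zeta_i)$. Form $X_\eps$ from $X$ by replacing $\gamma_i$ with $\eps$ whenever $|\gamma_i|<\eps$. The operator $(D+ZX_\eps^{-1})X_\eps$ is $O(\eps)$-close to $L$, so it is bounded below uniformly for small $\eps$. Its first factor is self-adjoint and bounded below in norm, hence invertible. Thus $L$ is a norm limit of operators with uniformly bounded inverses, and it is invertible.

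Finally, $L$ is block tridiagonal. Conjugating it by the weight $e^{\beta|i-j|}$, for fixed $j$, changes it by $O(\beta)$. For small $\beta$ this Combes--Thomas argument gives the exponential decay of $(L^{-1})_{ij}$, and with it invertibility on $\ell^\infty$.\qed

\subsection{Proof of Proposition~\ref{prop:cont}}

We use an elementary Poincar\'e inequality. If $b_i\ge0$ and $\sum_{|i-j|\le m}b_i\ge b>0$ for all $j\in\bZ$, then
\begin{equation}\label{eq:poincare}
\sum_i(\psi_{i+1}-\psi_i)^2+\sum_ib_i\psi_i^2\ge c\sum_i\psi_i^2,\qquad c=c(m,b)>0.
\end{equation}

(a) The path is a $0$-chain with $\gamma_i=\Gamma_i>0$. By \eqref{eq:turn} and \eqref{eq:poincare}, its operator $H$ is positive definite. Proposition~\ref{prop:inv} and the analytic implicit function theorem in $\ell^\infty$ continue it to some interval $[0,t_0]$ on which $H$ stays positive definite.

Fix $J=[t_0,t']$ with $t'<t_1$. We claim that there is $a_J>0$ with the following property: if $t\in J$ and a $t$-chain has $H\ge a$ for some $a>0$, then $H\ge a_J$.

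For a large constant $C$, the operator $C-H$ has nonnegative entries and norm at most $C-a$. By the Neumann series, $H^{-1}$ has nonnegative, exponentially decaying entries. So the bounded sequence of Proposition~\ref{prop:super} satisfies $\phi=H^{-1}(H\phi)\ge0$. The definition of $H$ now gives
\[
(H\phi)_i+\frac{\phi_{i-1}}{\tau_{i-1}}+\frac{\phi_{i+1}}{\tau_i}\le C_J\,\phi_i,
\]
and all terms on the left are nonnegative. Together with Proposition~\ref{prop:super}(a), this yields $c_J\le\phi_i\le t$ for all $i$, with $c_J>0$. For finitely supported $\psi$ we have the ground state identity
\[
\langle H(\phi\psi),\phi\psi\rangle
=\sum_i\frac{\phi_i\phi_{i+1}}{\tau_i}(\psi_{i+1}-\psi_i)^2+\sum_i\phi_i(H\phi)_i\psi_i^2.
\]
The claim follows from \eqref{eq:poincare}.

By Proposition~\ref{prop:inv}, a chain with $H\ge a_J$ continues within $J$ for a step of uniform length, along which $H\ge a_J/2$. By the claim, $H\ge a_J$ again. Finitely many steps reach $t'$.

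(b) We may assume that $I^\circ\ne\emptyset$. Suppose that $H\ge0$ has a kernel. By Perron--Frobenius, the kernel contains a strictly positive vector $\psi$. Summation by parts gives
\[
\sum_{i\in I^\circ}\psi_i(H\phi)_i
=-\frac{\psi_{i_-+1}\phi_{i_-}}{\tau_{i_-}}-\frac{\psi_{i_+-1}\phi_{i_+}}{\tau_{i_+-1}}.
\]
By Proposition~\ref{prop:super}(b), the left side is positive and the right side is not. So $H\ge0$ implies $H>0$. Over a compact range of $t$, the chains with $H\ge0$ therefore form a compact set which is open in the set of all chains. The operator $L$ is invertible on this set, and the continuation follows.\qed

\section{Persistence of tangencies}\label{sec:persist}

In this section we assume (A). For a family of chains and a point $c_*$, let $\Delta(t)$ be the squared distance from $c_*$ to the line through $q_0(t)$ and $q_1(t)$. We show that if flight $0$ is tangent to a ball centered at $c_*$, then it stays tangent as the balls shrink.

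Let $\bF\subset\bK\subset\bR$ be a field of finite transcendence degree. Let $a_1,\dots,a_k\in\bK$ be algebraically independent over $\bF$, and fix real power series $a_l(\eps)$ with $a_l(0)=a_l$. A \emph{deformation of order $m$} is an $\bF$-algebra homomorphism
\[
\Theta\colon\bK\to\bR[\eps]/(\eps^{m+1})
\]
such that $\Theta(x)\equiv x\pmod\eps$ for all $x$, and $\Theta(a_l)=a_l(\eps)$.

\begin{lemma}\label{lem:jets}
For $m\ge1$, every deformation of order $m-1$ lifts to order $m$. The lifts form a real affine space: any two differ by $\eps^m$ times a derivation $\bK\to\bR$ that vanishes on $\bF(a_1,\dots,a_k)$. A deformation is determined by its values on any subfield over which $\bK$ is algebraic.
\end{lemma}

\begin{proof}
By Hensel's lemma, a homomorphism congruent to the inclusion extends uniquely to an algebraic extension inside $\bR$. This gives the last claim. To construct a lift, complete $a_1,\dots,a_k$ to a transcendence basis and lift the images of the added elements arbitrarily. Nonzero polynomials in the basis are sent to units. So we obtain a homomorphism on the field that the basis generates, and then on $\bK$. It is a lift by uniqueness. Finally, $\Theta+\eps^m\partial$ is multiplicative exactly when $\partial$ obeys the Leibniz rule.
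\end{proof}

A deformation preserves every tangency, but it may push an infinite orbit along its stable and unstable directions. We use recurrence to remove this displacement. Let $\Omega$ be the space of bi-infinite paths modulo $\cL$, and let $f$ be the shift.

\begin{prop}\label{prop:persist}
Let $\mu$ be an $f$-invariant probability measure on $\Omega$. For $\mu$-almost every path the following holds. If flight $0$ is tangent to a ball of the table with center $c_*$ and radius $R_*$, then $\Delta(t)=R_*^2-t$ for all $0\le t<t_1$.
\end{prop}

\begin{proof}
For $\omega\in\Omega$, let $\cJ(\omega)$ be the space of all sequences $\xi$, bounded or not, with $L\xi=0$ at $t=0$. Since $\Gamma_i>0$, equation \eqref{eq:L} shows that $\xi$ is determined by $(\xi_0,\xi_1)$. We use the norm $|\xi|=|\xi_0|+|\xi_1|$.

Let $\cJ^s$ and $\cJ^u$ consist of the solutions that tend to zero as $i\to+\infty$ and as $i\to-\infty$, respectively. They intersect trivially by Proposition~\ref{prop:inv}. Given $\xi\in\cJ$, let $\xi'$ be $\xi$ with its entries at $i\ge1$ replaced by zero. Then $L\xi'$ has finite support. With $L^{-1}$ the inverse on $\ell^2$, we get $\xi^s=\xi'-L^{-1}(L\xi')\in\cJ^s$ and $\xi^u=\xi-\xi^s\in\cJ^u$. So $\cJ=\cJ^s\oplus\cJ^u$, and this splitting is measurable and invariant.

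Let $\bK(\omega)$ be the field of real numbers that are algebraic over $\bF(\rho_1,\dots,\rho_p,N_0,N_1)$. Two consecutive collisions determine all the others algebraically. Hence $\bK(\omega)$ contains the coordinates of every $N_i$ and $w_i$, as well as the flight lengths, and $\bK(f\omega)=\bK(\omega)$. We use deformations with $\Theta(\rho_l^2)=\rho_l^2-\eps$. One of order $m$ sends the path to a solution, modulo $\eps^{m+1}$, of the equations of an $\eps$-chain.

Let $\nu_i(t)$ be the normals of the family in Proposition~\ref{prop:cont}(a). We claim that for every $m$ and almost every $\omega$ there is a deformation of order $m$ with
\begin{equation}\label{eq:match}
\Theta(N_i)\equiv\nu_i(\eps)\pmod{\eps^{m+1}}\qquad\text{for all }i.
\end{equation}
This is trivial for $m=0$. Suppose that it holds for $m-1$. The deformation of order $m-1$ is then unique, by Lemma~\ref{lem:jets}. Each lift $\Theta$ of it defines a sequence $\xi$ by
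\[
\Theta(N_i)\equiv\nu_i(\eps)+\eps^m\xi_i/R_i\pmod{\eps^{m+1}}.
\]
Both $\Theta(N)$ and $\nu(\eps)$ solve the chain equations, so $\xi\in\cJ(\omega)$. These sequences form a nonempty affine subspace $\cA(\omega)\subset\cJ(\omega)$, and the shift maps $\cA(\omega)$ onto $\cA(f\omega)$.

The subspace $\cA(\omega)$ depends measurably on $\omega$. Indeed, it is cut out by requiring the truncated series to satisfy all polynomial relations over $\bF$ among $\rho_1,\dots,\rho_p,N_0,N_1$. The ideal of these relations takes only countably many values, since $\bF$ is countable and ideals are finitely generated. The Taylor coefficients of $\nu(t)$ are measurable, because they are computed recursively with $L^{-1}$.

By Poincar\'e recurrence, a measurable function that tends to zero along almost every forward orbit, or along almost every backward orbit, vanishes almost everywhere. The function $\min\{|\xi^u|:\xi\in\cA(\omega)\}$ tends to zero along backward orbits. Hence $\cA\cap\cJ^s\ne\emptyset$ almost everywhere. The function $\min\{|\xi|:\xi\in\cA(\omega)\cap\cJ^s(\omega)\}$ tends to zero along forward orbits. Hence $0\in\cA$ almost everywhere, which proves \eqref{eq:match}.

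Tangency is the relation $|c_*-y_0|^2-((c_*-y_0)\cdot w_0)^2=R_*^2$ in $\bK(\omega)$. Applying \eqref{eq:match} gives $\Delta(t)=R_*^2-t+O(t^{m+1})$ for every $m$. Since $\Delta$ is analytic, the proposition follows.
\end{proof}

Once some of the balls have become points, only finite chains are needed.

\begin{lemma}\label{lem:persist}
Let $l<p$, and let $c_*$ and $R_*$ be the center and radius of a ball of the table. Consider a finite $\rho_l^2$-chain with $i_-\le0<i_+$ and $H\ge0$. If
\begin{equation}\label{eq:tangent}
\Delta(t)=(R_*^2-t)_+
\end{equation}
holds at $t=\rho_l^2$, then it holds along the continuation for $\rho_l^2\le t<\rho_{l+1}^2$.
\end{lemma}

\begin{proof}
The numbers $a_k=\rho_k^2-\rho_l^2$, $k>l$, are algebraically independent over $\bF$. They include all the nonzero squared radii of the chain. By Propositions~\ref{prop:cont}(b) and~\ref{prop:inv}, $L$ is invertible.

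Apply Lemma~\ref{lem:jets} to the field generated over $\bF$ by the $a_k$ and the data of the chain, with $a_k(\eps)=a_k-\eps$. A deformation of any order fixes the endpoints $c_{i_\pm}$, and it sends the chain to a truncated formal solution at $t=\rho_l^2+\eps$. Since $L$ is invertible, this solution is the Taylor polynomial of the continuation. At $t=\rho_l^2$, the right side of \eqref{eq:tangent} is either $0$ or one of the $a_k$. So \eqref{eq:tangent} holds to all orders, and hence on the whole interval.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:plane}}\label{sec:final}

Let $\widehat\Omega$ be the space of bi-infinite sequences, modulo $\cL$, that list all the nontangential collisions of a trajectory together with any subset of its tangencies. Equivalently, consecutive points lie on different spheres, the segments between them avoid the open balls, and the reflection law holds. These conditions are closed, so $\widehat\Omega$ is compact. The shift is a homeomorphism, and the cosine $\Gamma_0\ge0$ is continuous. We reduce the conclusions of Theorem~\ref{thm:main} to one property:
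\begin{itemize}
\item[(Z)] For every invariant probability measure on $\widehat\Omega$, almost no trajectory has a tangency.
\end{itemize}

\begin{lemma}\label{lem:Z}
Property \textup{(Z)} implies all the conclusions of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
The orbits of $T$ embed in $\widehat\Omega$, which gives the statement about $\cS_0$. Let $\eps>0$. We claim that there are $\delta>0$ and $n_0$ such that, throughout $\widehat\Omega$,
\begin{equation}\label{eq:uniform}
\#\{0\le i<n:\Gamma_i\le\delta\}\le\eps n\qquad\text{for all }n\ge n_0.
\end{equation}
Otherwise, take counterexamples with $\delta\to0$ and $n\to\infty$. A limit of their empirical measures is invariant, and it gives mass at least $\eps$ to each closed set $\{\Gamma_0\le\delta\}$. It therefore charges $\{\Gamma_0=0\}$, contrary to (Z). The statements about $G_n$ and $s_0$ follow from \eqref{eq:uniform}, and the one about $K_n$ from \eqref{eq:KG}.
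\end{proof}

\subsection{Arbitrary dimension}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (Z) fails for some measure. Induce on $\{\Gamma_0>0\}$, which has bounded return times, and delete the tangential entries. This gives an invariant probability measure on $\Omega$ for which, with positive probability, flight $0$ is tangent to a ball.

Choose such a path for which Proposition~\ref{prop:persist} holds. By recurrence, we may also assume that the least radius $\rho_l$ among the $R_i$ occurs infinitely often in both directions. Let $c_*$ and $R_*$ be the center and radius of the tangent ball. Then $\Delta(t)=R_*^2-t$ for $0\le t<\rho_l^2$. In particular, $R_*\ge\rho_l$.

Let $i_-\le0<i_+$ be the indices closest to flight $0$ at which $R_i=\rho_l$. Let $t\uparrow\rho_l^2$ along a sequence for which the normals converge. The limit is a finite $\rho_l^2$-chain on $\{i_-,\dots,i_+\}$ that satisfies \eqref{eq:tangent}. Its operator $H$ is a limit of principal submatrices of positive operators, so $H\ge0$.

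If $l<p$, continue this chain by Proposition~\ref{prop:cont}(b) and apply Lemma~\ref{lem:persist}. Pass to a limit as $t\uparrow\rho_{l+1}^2$, and restrict to the indices between the nearest balls that have become points. We again have $H\ge0$ and \eqref{eq:tangent}. After finitely many steps $t=\rho_p^2$. The chain is then the segment $[c_0,c_1]$, and $\Delta=0$.

So $c_0$, $c_*$ and $c_1$ are collinear. By (B), the three balls have a common radius $R$. Now return to the original path. The line of flight $0$ meets these three disjoint balls in the order $0,*,1$. Each intersection contains the orthogonal projection of the center onto the line. Hence
\begin{equation}\label{eq:between}
c_*=(1-b)c_0+bc_1\qquad\text{for some }0<b<1.
\end{equation}
Collisions $0$ and $1$ are nontangential, so $c_0$ and $c_1$ are at distance less than $R$ from the line. By convexity, so is $c_*$. This contradicts the tangency. Thus (Z) holds, and Lemma~\ref{lem:Z} completes the proof.
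\end{proof}

\begin{rmk}
Limits of orbits of nearby tables belong to $\widehat\Omega$. So \eqref{eq:uniform} gives $G_{n_0}\le\eps n_0$ for all tables in a neighborhood. Since $G_n$ is subadditive, \eqref{eq:KG} shows that for each $\Lambda>1$ the bound $K_n=O(\Lambda^n)$ holds on an open set of full measure in the space of tables. In particular, it holds for a dense set of tables with rational centers and radii.
\end{rmk}

\subsection{Bounded complexity in the plane}

For $d=2$, two tangencies pin down the trajectory between them, and no recurrence is needed.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Take three tangencies of one trajectory. Label the first by $0$, the last by $k$, and the nontangential collisions between them by $1,\dots,k-1$. The middle tangency lies on some flight $j$. Let $c_*$ and $R_*$ be the center and radius of its disc. We show that $k=1$.

Write the direction of flight $i$ as $v_i=(\cos\beta_i,\sin\beta_i)$, and put $v_i^\perp=(-\sin\beta_i,\cos\beta_i)$. Adding $2\pi$ where necessary, choose the angles successively so that the outward normal at collision $i$, $0<i<k$, has angle $\frac12(\beta_{i-1}+\beta_i+\pi)$. Put $\alpha_i=\frac12(\beta_i-\beta_{i-1})$. This normal has component $\cos\alpha_i$ along both $v_{i-1}^\perp$ and $v_i^\perp$. At the two ends the corresponding component is $\pm1$, and we fix $\alpha_0,\alpha_k\in\{0,\pi\}$ accordingly.

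Now let the $p$ radii vary independently in the box $\prod_l[0,\rho_l]$. Write $r_i$ and $r_*$ for the resulting radii of our discs. Consider the system
\begin{equation}\label{eq:planar}
(c_{i+1}-c_i)\cdot v_i^\perp+r_{i+1}\cos\alpha_{i+1}-r_i\cos\alpha_i=0,\qquad0\le i<k,
\end{equation}
for $\beta\in(\bR/4\pi\bZ)^k$. Our trajectory solves it at the original radii.

At any solution, equation $i$ provides a line of direction $v_i$ that cuts discs $i$ and $i+1$ in chords of half-lengths $r_i|\sin\alpha_i|$ and $r_{i+1}|\sin\alpha_{i+1}|$. The discs are disjoint, so
\[
|(c_{i+1}-c_i)\cdot v_i|>r_i|\sin\alpha_i|+r_{i+1}|\sin\alpha_{i+1}|.
\]
The left side is the modulus of the $\beta_i$-derivative of the first term in \eqref{eq:planar}. The right side bounds the sum of the moduli of all $\beta$-derivatives of the other two terms. So the Jacobian is strictly diagonally dominant at every solution. The solution set is compact, and hence it is a covering of the box. Our solution therefore extends analytically over the whole box.

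The middle tangency reads
\begin{equation}\label{eq:middle}
(c_*-c_j)\cdot v_j^\perp-r_j\cos\alpha_j=\pm r_*.
\end{equation}
Equations \eqref{eq:planar} and \eqref{eq:middle} are polynomial over $\bF$ in the radii and in $\cos(\beta_i/2)$, $\sin(\beta_i/2)$. Use deformations with $\Theta(\rho_l)=\rho_l+\eps u_l$, where $u\in\bR^p$ is arbitrary. As in Lemma~\ref{lem:persist}, we find that \eqref{eq:middle} holds to all orders in every direction. So it holds on the whole box.

With all radii zero, \eqref{eq:planar} and \eqref{eq:middle} show that $c_j$, $c_*$ and $c_{j+1}$ are collinear. As in \eqref{eq:between}, $c_*=(1-b)c_j+bc_{j+1}$ with $0<b<1$. Substituting gives
\[
r_*=\bigl|(1-b)r_j\cos\alpha_j+b\,r_{j+1}\cos\alpha_{j+1}\bigr|
\]
on the whole box. First set to zero all of the $p$ radii except the one that $r_*$ represents. This shows that $R_j=R_{j+1}=R_*$. At the original radii we then get $|\cos\alpha_j|=|\cos\alpha_{j+1}|=1$. So both ends of flight $j$ are tangencies, and $k=1$.

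Thus $G_n\le\max\{2,1+\tau_{\max}/\tau_{\min}\}$, and $K_n$ is bounded by \eqref{eq:KG}. Every trajectory has finitely many tangencies, so (Z) follows by recurrence, and Lemma~\ref{lem:Z} applies.
\end{proof}

\subsection{Measures of maximal entropy}

\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
The two main theorems of~\cite{DK} state the following for the MME of a planar finite horizon dispersing billiard. If $h>s_0\log4$, then correlations of H\"older observables are $O(n^{-h/(s_0\log2)+2+\eps})$ for every small $\eps>0$. If $h>s_0\log8$, then H\"older observables of mean zero satisfy the almost sure invariance principle with rate $o(n^q)$ for every $q>(h/(s_0\log2)-1)^{-1}$.

Their entropy $h$ is the supremum of the entropies of invariant measures, so it agrees with ours by Corollary~\ref{cor:mme}. It is positive, since the smooth invariant measure has positive entropy. By Theorem~\ref{thm:plane}, $s_0$ can be taken arbitrarily small.
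\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mme}]
We first recall the standard convexity argument showing that an element of $\widehat\Omega$ is determined by its sequence of balls. Take two elements $(y_i)$ and $(y_i')$ with the same balls, and with flight lengths $\tau_i$ and $\tau_i'$. The bounded sequence $V_i=(w_i-w_i')\cdot(y_i-y_i')$ satisfies
\[
V_{i+1}-V_i=(\tau_i+\tau_i')(1-w_i\cdot w_i')
+2R_{i+1}(\Gamma_{i+1}+\Gamma_{i+1}')(1-N_{i+1}\cdot N_{i+1}').
\]
Both terms are nonnegative, so they tend to zero as $|i|\to\infty$. Hence $y_i-y_i'\to0$ along the indices with $\Gamma_i\ge\Gamma_*$. By \eqref{eq:turn} and monotonicity, $V_i\equiv0$. The two trajectories then have the same directions and the same nontangential collision points, so they coincide.

Let $\Sigma\subset\widehat\Omega$ be the closure of the set of regular orbits. Coding by consecutive pairs of balls, modulo $\cL$, conjugates $\Sigma$ to a subshift on a finite alphabet. Its words of length $n$ are the elements of $\cW_n$. So $\Sigma$ has topological entropy $h$, and entropy is upper semicontinuous on its invariant measures.

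By (Z), the invariant measures of $\Sigma$ and those of $T$ are all carried by regular orbits, so they correspond exactly. The variational principle for subshifts gives the first claim. The flight time $\tau_0$ is continuous and positive on $\Sigma$. Hence $h_\mu(T)/\int\tau_0\,d\mu$ also attains its maximum, and Abramov's formula gives the second claim.
\end{proof}

\end{document}
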